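# Simultaneous collisions and first integrals of the Newtonian N-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the planar Newtonian problem of $N\ge4$ bodies with arbitrary positive masses, we prove that on each level of the energy and the angular momentum every real analytic first integral of the reduced problem is constant. This includes the critical and the positive energies, where no motion is recurrent. We also prove, in the plane and in space, that no level is smoothly foliated by invariant Lagrangian manifolds. In contrast, the three body problem with nonnegative energy and nonzero angular momentum has the largest possible number of analytic first integrals.

## 1. Introduction.

Let $N$ bodies with positive masses $m_i$ move in $E=\mathbb R^d$, $d\in\{2,3\}$, under the potential
$$U(x)=\sum_{i<j}\frac{m_im_j}{|x_i-x_j|}.$$
We fix the center of mass at the origin and use the mass inner product. We write $\omega$ for the symplectic form, $H=\frac12\|\dot x\|^2-U(x)$ for the energy, $C$ for the angular momentum and $I=\|x\|^2$ for the moment of inertia. Collisions are excluded from the phase space. We denote by $\mathcal L_h$ the level $H=h$, and by $\mathcal L_{h,c}$ the set of regular points of the map $(H,C)$ in the level $H=h$, $C=c$.

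Is the motion on such a level integrable? This question motivates the study by Maderna [12] of the Hamilton-Jacobi equation for $h\geq0$. He proves that the critical equation of the three body problem has no smooth homogeneous solution, which rules out certain invariant Lagrangian graphs. For $h\ge0$ the usual sources of non-integrability are missing. Since $\ddot I=4h+2U>0$, there are neither periodic orbits nor horseshoes. Moreover, on the open set of hyperbolic motions the limit velocities are analytic first integrals [3, 6].

The classical negative results concern algebraic integrals (Bruns [2]) and integrals which are analytic in small masses (Poincaré [15]). For fixed masses, Tsygvintsev [18] and Combot [4], among others, excluded complete systems of integrals meromorphic in the complex phase space. Recently Maciejewski, Przybylska and Combot [11] proved that the planar problem has no complete system of rational integrals on any complex level with $(h,c)\neq(0,0)$. These results do not apply to functions defined only on the real phase space. There, horseshoes are known for three bodies with negative energy (see [8]), and Shibayama [16] has used triple collision to treat the isosceles problem.

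We will prove the following theorems, which hold for all positive masses.

**Theorem 1.1.** *Let $d=2$, $N\ge4$ and $(h,c)\in\mathbb R^2$. Every real analytic first integral $f:\mathcal L_{h,c}\to\mathbb R$ which is invariant under rotations is constant. The invariance need only be assumed when $N=4$ and $c=0$.*

We call a distribution on a level $\mathcal L$ *Lagrangian* if it is its own $\omega$-orthogonal in $T\mathcal L$.

**Theorem 1.2.** *Let $d\in\{2,3\}$, $N\ge4$, and let $\mathcal L$ be any of the levels $\mathcal L_h$ or $\mathcal L_{h,c}$.*

*(a) No Lagrangian distribution of class $C^\infty$ on $\mathcal L$ is invariant under the flow. In particular, no energy level is smoothly foliated by invariant Lagrangian manifolds.*

*(b) There is no system of real meromorphic first integrals on $\mathcal L$, independent on a dense open set, whose regular common level sets are isotropic.*

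Part (b) excludes both Liouville and noncommutative integrability. Theorem 1.1 and part (b) are false for $N=3$, $h\ge0$, $c\ne0$ (proposition 5.1). Thus *for nonnegative energy and nonzero angular momentum, the problem is analytically integrable if and only if $N\le3$.* We do not treat the remaining levels of the three body problem, nor the existence of a single additional integral in space.

The obstruction comes from simultaneous binary collisions. Martínez and Simó [13, 14] discovered that the passage near such a collision has only finite differentiability. Duignan and Dullin [5] traced this to the first coupling term between the two binaries, which is also the decisive term here. We show that the branching of the passage map forces real invariant objects to be invariant under a complex monodromy. The use of monodromy against integrability, including in the real analytic category, is due to Ziglin [19, 20].

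## 2. Simultaneous binary collisions.

### 2.1. Osculating elements.

Let $q_1,q_2$ be the vectors $x_2-x_1$ and $x_4-x_3$, each multiplied by the square root of the reduced mass of its pair. Let $y$ be the configuration of $N-2$ bodies obtained by replacing each pair by its center of mass, and let $p=\dot y$. Let $R$ be the vector from the first center to the second. Then
$$H=h_1+h_2+\tfrac12\|p\|^2-W,\qquad h_j=\tfrac12|\dot q_j|^2-\frac{k_j}{r_j},$$
where $r_j=|q_j|$ and $k_j>0$. We always suppose that $y$ has no collisions. The function $W$ is then analytic near $q_1=q_2=0$, and the choice of the centers removes the terms linear in $q_1$ or in $q_2$. Thus
$$W=W_0(y)+W_1(q_1,y)+W_2(q_2,y)+W_{12}(q_1,q_2,R).$$
Here $W_0$ is the Newtonian potential of $y$, $W_j=O(|q_j|^2)$, and the lowest term of $W_{12}$ is
$$Q=\tfrac14\,(q_1\cdot\nabla)^2(q_2\cdot\nabla)^2\,|R|^{-1}.$$

We use the classical universal variables of the Kepler problem. Let $(\theta_j,\ell_j)$ be canonical coordinates on $T^*S^{d-1}$, representing a unit vector $e_j$ and a vector $w_j\perp e_j$. In the plane $\theta_j$ is the polar angle of $e_j$, and $w_j=\ell_je_j^\perp$. Let $\rho_j$ be the small root of $w_j\cdot w_j=2k_j\rho_j+2h_j\rho_j^2$, and put
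$$G_n=\sum_{m\ge0}\frac{(2h_j)^m s_j^{2m+n}}{(2m+n)!}.$$
The Kepler motion with energy $h_j$ and angular momentum $e_j\wedge w_j$, whose pericenter is $\rho_je_j$ at time $\tau_j$, is given by
$$q_j=(\rho_j-k_jG_2)\,e_j+G_1w_j,\qquad t-\tau_j=\psi_j:=\rho_jG_1+k_jG_3,\qquad r_j=\frac{\partial\psi_j}{\partial s_j}.\tag{1}$$
These formulas are analytic at $w_j=0$. They are homogeneous if $s_j,\ell_j,q_j,\psi_j,h_j$ have weights $1,1,2,3,-2$.

Write $\mathbf h=(h_1,h_2)$. At each fixed time the elements $a=(\theta,\ell,\mathbf h,\tau,y,p)$ are local canonical coordinates, in which
$$X_F=F_\ell\,\partial_\theta-F_\theta\,\partial_\ell+F_\tau\,\partial_{\mathbf h}-F_{\mathbf h}\,\partial_\tau+F_p\,\partial_y-F_y\,\partial_p,\qquad \{F,G\}=X_GF.$$
The equations of motion are
$$\dot a=X_{\|p\|^2/2-W},\tag{2}$$
where $W$ is regarded as a function of $(a,t)$ by means of (1).

### 2.2. Collision motions.

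We call $b=(\theta,\mathbf h,y,p)$ a *collision datum*. For small $\varepsilon>0$ we introduce the scaled variables
$$\ell=\varepsilon\hat\ell,\qquad \tau=\varepsilon^3\hat\tau,\qquad s=\varepsilon\hat s,\qquad t=\varepsilon^3\hat t,\qquad r_j=\varepsilon^2\hat r_j,\qquad \psi_j=\varepsilon^3\hat\psi_j.$$

**Lemma 2.1.** *Let $b$ vary in a small complex neighborhood of a compact set of real data, and let $(\hat\ell,\hat\tau)$ vary in a bounded complex set. There are $t_0,T>0$ with the following properties.*

*1. There is a unique solution of (2) on $[-t_0,0)$ with $\ell=o(|t|^{1/3})$, $\tau=o(t)$ and $(\theta,\mathbf h,y,p)\to b$ as $t\to0$. Its value $N_0^-(b)$ at time $-t_0$ is holomorphic in $b$.*

*2. For small $\varepsilon$, the solution with value $a=(b,\varepsilon\hat\ell,\varepsilon^3\hat\tau)$ at time $-T\varepsilon^3$ extends back to time $-t_0$, where its value is $N^-_\varepsilon(a)=N^-_0(b)+O(\varepsilon)$. The differential of $N_\varepsilon^-$ with respect to the unscaled elements converges uniformly to an invertible linear map which extends $dN^-_0(b)$.*

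*The same holds for positive times, with maps $N_0^+$ and $N_\varepsilon^+$.*

*Proof.* Put $\sigma=|t|^{1/3}$ and consider the domain $|\ell_j|<\chi\sigma$, $|\tau_j|<\chi\sigma^3$. If $\chi$ and $t_0$ are small, the second equation of (1) has a holomorphic solution $s_j$ close to the real root $(6t/k_j)^{1/3}$, and this is the branch we use. By homogeneity
$$W-W_0=\sigma^4\,\Phi(\theta,\ell/\sigma,\sigma^2\mathbf h,\tau/\sigma^3,y,\sigma)$$
with $\Phi$ holomorphic and bounded. On a slightly smaller domain we obtain
$$\dot\theta=O(\sigma^3),\quad\dot\ell=O(\sigma^4),\quad\dot{\mathbf h}=O(\sigma),\quad\dot\tau=O(\sigma^6),\quad \dot p-\nabla W_0=O(\sigma^4).\tag{3}$$
The differential of the vector field is $O(|t|^{-2/3})$, which is integrable. Picard iteration proves the first statement.

If $T$ is large, the solutions of the second statement start well inside the domain, and they remain there by (3). At time $-T\varepsilon^3$ they are at distance $O(\varepsilon)$ from the solution of the first statement. Gronwall's lemma propagates this bound. Dominated convergence in the variational equation gives the limit of the differentials. $\square$

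The motions through $N_0^-(b)$ and $N^+_0(b)$ are the *collision* and the *ejection* with datum $b$. Their energy and angular momentum are
$$h_1+h_2+\tfrac12\|p\|^2-W_0(y)\qquad\text{and}\qquad C'(y,p),$$
where $C'$ is the angular momentum of the $N-2$ bodies. Hence every level contains such motions, and we can choose them planar. When $d=3$ we also take $e_1,e_2$ not parallel, so that $(H,C)$ is a submersion along them.

### 2.3. Complex time.

From now on, $O(\varepsilon^n)$ applied to a function of the scaled variables means a bound on a fixed complex neighborhood. Such estimates can be differentiated with respect to these variables.

We regard $\hat s_1,\hat s_2$ as additional variables, subject to $\hat\tau_1+\hat\psi_1=\hat\tau_2+\hat\psi_2=\hat t$. The motion is then given by
$$\frac{d}{d\hat t}=\frac{Y_1}{\hat r_1}+\frac{Y_2}{\hat r_2}+Y_0,\tag{4}$$
where $Y_j$ acts only on the variables of the $j$-th binary, and $Y_0$ only on $(y,p)$. The three fields are holomorphic, also in $\varepsilon$. Indeed, the dependence of $s_j$ on the elements contributes to (2) the term $r_j^{-1}W_{s_j}X_{\tau_j+\psi_j}$, where the last field is computed at fixed $s_j$. This term annihilates $\tau_j+\psi_j$, so $r_j\dot s_j$ is holomorphic too.

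For $\varepsilon=0$ the scaled elements are constant, and the leaves of (4) are the smooth parts of the plane cubics
$$\Gamma:\quad \hat\tau_1+\hat\psi_1(\hat s_1)=\hat\tau_2+\hat\psi_2(\hat s_2),\qquad \hat\psi_j=\frac{\hat w_j\cdot \hat w_j}{2k_j}\,\hat s_j+\frac{k_j}{6}\,\hat s_j^3.$$
For planar data, $\hat r_j$ vanishes at $\hat s_j=\pm i\hat\ell_j/k_j$, that is, at the times
$$t_j^\pm=\hat\tau_j\pm i\,\hat\ell_j^{\,3}/(3k_j^2).$$

The branches used in lemma 2.1 define two base points on $\Gamma$, over $\hat t=-T$ and $\hat t=T$. Let $\alpha$ be a path in the smooth part of $\Gamma$ whose ends are base points. For small $\varepsilon$ it has a holonomy $P_\alpha$ between the corresponding sections $\hat t=\pm T$. This map is symplectic, it preserves $H$ and $C$, and it tends to the identity in the scaled variables. By homogeneity, as in (3), the changes along $\alpha$ are
$$\Delta(\theta,\hat\ell,\hat\tau,\varepsilon^2\mathbf h)=O(\varepsilon^6),\qquad \Delta(y,p)=O(\varepsilon^3),\qquad y-y^0=O(\varepsilon^{10}).\tag{5}$$
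Here $y^0(t)$ is the solution of $\ddot y=\nabla W_0(y)$ with the same initial condition.

## 3. Monodromy and invariant Lagrangian distributions.

Take a real planar datum $b$ of the level $\mathcal L$, and put $\hat\tau_j=0$, $\hat\ell_j=(3k_j^2)^{1/3}$. We call these the *reference elements*. For them $t_1^\pm=t_2^\pm=\pm i$.

Let $\beta$ be the following loop in $\Gamma$. The time $\hat t$ goes from $-T$ to $0$, then up to a small circle centered at $i$, twice around this circle, and back the same way. We write $P^+=P_\beta$, and $P^-$ for its complex conjugate. Both maps are defined on a fixed neighborhood of the reference elements.

### 3.1. Real invariants are invariant under the monodromy.

**Proposition 3.1.** *Consider the points of the complexified level where $(\hat\ell,\hat\tau)$ is close to its reference value and the other elements are at distance $O(\varepsilon)$ from $b$. The following holds there for small $\varepsilon$, locally uniformly in $b$.*

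*1. If $f$ is a real meromorphic first integral on $\mathcal L$, then $f\circ N^-_\varepsilon$ is invariant under $P^\pm$.*

*2. Let $\Lambda$ be a smooth invariant distribution on $\mathcal L$, and let $n>0$. If $\Lambda$ is replaced by its Taylor polynomial of sufficiently high degree at $N_0^-(b)$, then its pullback by $N_\varepsilon^-$ is invariant under $P^\pm$ up to an error $O(\varepsilon^n)$.*

In the second statement, $\Lambda$ is written as the graph of a matrix function in an analytic chart of $\mathcal L$.

*Proof.* In this proof we also divide by $\varepsilon$ the deviation of $(\theta,\mathbf h,y,p)$ from $b$. The level then converges to a linear space, and the holonomies still converge to the identity. Every planar path of values of $(\hat\ell,\hat\tau)$ lifts to the level by adjusting $h_1$ and $p$.

By lemma 2.1, the functions $F^\pm=f\circ N^\pm_\varepsilon$ are meromorphic and single valued on the whole bounded region we will use. Call a path in $\Gamma$ *admissible* if its holonomy carries the function attached to its initial base point to the function attached to its final one. Products and inverses of admissible paths are admissible. By analytic continuation, admissibility also persists when the elements and the path are deformed together. We will use finitely many compact deformations, so a single bound on $\varepsilon$ serves for all of them.

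Start with real planar elements close to the reference ones, such that $t_1^+$ and $t_2^+$ have different real parts and different imaginary parts. The real path from $-T$ to $T$ is admissible, since for real elements it follows a motion without collisions. This path lies on the *real sheet* of $\Gamma$, which covers once the $\hat t$-plane slit along the vertical half lines going from the points $t_j^\pm$ away from the real axis.

Consider the segments $[t_1^+,t_2^-]$ and $[t_1^+,t_2^+]$. Each of them is doubly covered by an arc through a critical point in the $\hat s_1$-plane, and by a similar arc in the $\hat s_2$-plane. The fiber product of the two arcs is a circle in $\Gamma$. We call these circles $v_1$ and $v_2$ respectively. Each is the vanishing cycle of the node which appears when $\hat\tau_2$ is moved so as to contract its segment.

We use the Picard-Lefschetz theorem [1]: a turn of $\hat\tau_2$ around such a critical value acts on $\Gamma$ as a Dehn twist along the vanishing cycle $v$. Thus a path $\alpha'\alpha''$ which crosses $v$ only once, transversally, at the end of $\alpha'$, is changed into $\alpha'v^{\pm1}\alpha''$. If the original path is admissible, then so is the loop $\alpha'v\,\alpha'^{-1}$.

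The real path crosses $v_1$ once. Hence the loop which reaches $v_1$ along the real path and goes around it is admissible. Orient it so that it first goes up to $t_1^+$ on the real sheet.

This loop crosses $v_2$ exactly once, at that point. Indeed, the two circles can only meet over $t_1^+$. There $\hat s_2$ takes two values on each circle: its value on the real sheet, and its value across the slit of $t_2^-$ or of $t_2^+$ respectively. The last two values are different, since the triple cover defined by $\hat\psi_2$ is connected. The crossing is transversal because the segments have different directions. Therefore $v_2$, reached along the real sheet, is an admissible loop.

Over a small disc centered at $i$, the component of $\Gamma$ which contains $v_2$ is an annulus with core $v_2$. Each of its boundary components covers the boundary circle twice. So our last loop is homotopic to $\beta^{\pm1}$. This proves the first statement for $P^+$, and conjugation gives it for $P^-$.

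For the second statement, replace $\Lambda$ by its Taylor polynomials of degree $m$ at both points $N^\pm_0(b)$. The failure of a holonomy to carry one pullback to the other is measured by a holomorphic matrix, which we call the defect. It is $O(\varepsilon^{-A})$, with $A$ independent of $m$. For the real path, the defect is $O(\varepsilon^{m-A})$ at real points, by lemma 2.1.

Now apply the two constants theorem along a finite chain of polydiscs. After any of the deformations above, it bounds the defect by $O(\varepsilon^{\vartheta m-A})$ on a complex neighborhood, where $\vartheta>0$ is independent of $m$ and $\varepsilon$. Bounds of this form are preserved by products and inverses, with a larger $A$. The preceding argument therefore gives such a bound for $\beta$, and it suffices to take $m$ large. $\square$

### 3.2. The structure of the monodromy.

For planar configurations we write $(\varrho,\varphi)$ for the polar coordinates of $R$.

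**Lemma 3.2.** *The maps $P^\pm$ fix pointwise two conjugate hypersurfaces $\delta^\pm=0$, along which*
$$dP^\pm(v)=v+2\kappa^\pm\,d\delta^\pm(v)\,X_{\delta^\pm}.\tag{6}$$
*At planar points we have, for some constant $\gamma\ne0$,*
$$\delta^\pm=\tau_1-\tau_2\pm i(\Theta_1-\Theta_2)+O(\varepsilon^9),\qquad \Theta_j(\ell_j,h_j)=\frac{\ell_j^3}{3k_j^2}-\frac{2h_j\ell_j^5}{5k_j^4}+O(\varepsilon^7),\tag{7}$$
$$\{\delta^+,\delta^-\}=-\frac{4i}{5}\Big(\frac{\ell_1^5}{k_1^4}+\frac{\ell_2^5}{k_2^4}\Big)+O(\varepsilon^7),\tag{8}$$
$$\kappa^+=\gamma\,(\ell_1\ell_2)^{5/2}\varrho^{-5}e^{-2i(\theta_1+\theta_2-2\varphi)}\,\big(1+O(\varepsilon^2)\big).\tag{9}$$

*Proof.* Near the node over $\hat t=i$ we have $Y_j\hat r_j\ne0$. Choose coordinates $(\hat r_1,\hat r_2,\zeta)$ there, and put $\lambda=\hat r_2/\hat r_1$. By (4), $d\zeta/d\hat r_1$ is holomorphic for $\lambda\neq0$, and
$$\hat r_1\frac{d\lambda}{d\hat r_1}=\frac1\lambda\,\frac{Y_2\hat r_2}{Y_1\hat r_1}-\lambda,\qquad \frac{d\hat t}{d\hat r_1}=\frac{\hat r_1}{Y_1\hat r_1}.$$
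For $\hat r_1=0$, the first right hand side has two zeros in $\lambda$, with derivative $-2$. We take the one corresponding to the real sheet. Since $-2$ is not a positive integer, the Briot-Bouquet theorem [9] gives a holomorphic solution for each initial value of $\zeta$, depending holomorphically on this value and on $\varepsilon$.

On such a solution $\hat t$ is a double cover of a disc, so the solution closes up along $\beta$. Following these solutions back to $\hat t=-T$ we obtain fixed points of $P^+$. For $\varepsilon=0$ they parametrize the hypersurface $t_1^+=t_2^+$, hence they form a smooth hypersurface for small $\varepsilon$.

Let $i\Theta_j$ be the value of $\psi_j$ at the critical point under consideration. Its expansion in (7) follows from (1). Where $r_1=r_2=0$, the osculating elements satisfy exactly $\tau_1+i\Theta_1=\tau_2+i\Theta_2$. The estimates (5) hold up to this point, since $d\hat t/\hat r_j$ is holomorphic along the solution. This proves (7), also at nonplanar points if $\ell_j$ is replaced by $|w_j|$. It follows that
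$$\{\delta^+,\delta^-\}=2i(\partial_{h_1}\Theta_1+\partial_{h_2}\Theta_2)+O(\varepsilon^9),$$
which is (8). Formula (6) holds because a linear symplectic map fixing a hyperplane pointwise is a transvection.

To find $\kappa^+$ we compute
$$h_1\circ P^+-h_1=-\int_\beta \partial_{\tau_1}W\,dt.$$
The form under the integral is $O(\varepsilon^4)$. By (5), we can freeze the elements of the binaries and replace $y$ by $y^0$ with an error $O(\varepsilon^{10})$. The term $W_1$ then contributes nothing, because inside the circle $W_1dt$ is a holomorphic form in $s_1$. Hence
$$h_1\circ P^+-h_1=-\varepsilon^8\,\partial_{\hat\tau_1}\int_\beta \hat Q\,d\hat t+O(\varepsilon^{10}),\tag{10}$$
where $\hat Q$ is the value of $\varepsilon^{-8}Q$ for $\varepsilon=0$.

Expand $\hat Q$ in the local coordinates $z_j=(\hat t-t_j^+)^{1/2}$. Only the terms odd in both variables contribute. With $\hat\delta=t_1^+-t_2^+$, a residue at infinity gives $\int_\beta z_1z_2\,d\hat t=\pm\pi i\hat\delta^2/2$. Therefore
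$$\int_\beta\hat Q\,d\hat t=\pm\pi i\,\frac{\partial_{\hat s_1}\partial_{\hat s_2}\hat Q}{(\hat\psi_1''\hat\psi_2'')^{1/2}}\;\hat\delta^2+O(\hat\delta^3),$$
with the derivatives taken at the critical points. At these points, with $n_j=e_j+ie_j^\perp$,
$$\hat q_j=\hat\ell_j^{\,2}n_j/k_j,\qquad \partial_{\hat s_j}\hat q_j=-i\hat\ell_jn_j,\qquad \hat\psi_j''=i\hat\ell_j.$$
Finally, $n_j\cdot\nabla=2e^{-i\theta_j}\partial/\partial\bar R$ in complex notation, so
$$(n_1\cdot\nabla)^2(n_2\cdot\nabla)^2|R|^{-1}=105\,\varrho^{-5}e^{-2i(\theta_1+\theta_2-2\varphi)}.$$
Comparing (10) with (6) gives (9). $\square$

Let $Z$ be the manifold $\delta^+=\delta^-=0$. Its planar part is a graph
$$\hat\tau_2=\hat\tau_1+O(\varepsilon^6),\qquad \hat\ell_2=(k_2/k_1)^{2/3}\,\hat\ell_1+O(\varepsilon^2),\tag{11}$$
defined by real equations. In particular $Z$ has real planar points in $\mathcal L$ at which proposition 3.1 applies. On $Z$ we define
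$$J=\kappa^+\kappa^-\{\delta^+,\delta^-\}^2.$$
At planar points, (8), (9) and (11) give
$$J=\mathrm{const}\cdot\ell_1^{20}\varrho^{-10}\big(1+O(\varepsilon^2)\big)\ne0.\tag{12}$$

**Corollary 3.3.** *At such a point $z\in Z\cap\mathcal L$ there are formal vector fields $X^+,X^-,X^0$, tangent to the level, which annihilate $F=f\circ N_\varepsilon^-$ for $f$ as in proposition 3.1. They satisfy $\omega(X^+,X^-)(z)\neq0$. Their values at $z$ span the same space as $X_{\delta^+},X_{\delta^-},X_{\log J}$, for any extension of $J$ outside $Z$.*

*Proof.* By (6), $P^\pm$ acts unipotently on each space of jets at $z$. Its logarithm is therefore a formal vector field, whose flow has Taylor coefficients polynomial in time. The invariance of $\omega$, $H$, $C$ and $F$ holds at integer times, hence at all times. (If $F$ is a quotient, we first clear denominators.)

The logarithm is thus Hamiltonian, and it vanishes on $\delta^\pm=0$. Its Hamiltonian can be written $\tilde\kappa^\pm(\delta^\pm)^2$, and (6) shows that $\tilde\kappa^\pm=\kappa^\pm$ on that hypersurface. Since $\kappa^\pm(z)\ne0$, the Hamiltonian is the square of the formal series $u^\pm=\delta^\pm\sqrt{\tilde\kappa^\pm}$.

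Dividing the logarithm by $2u^\pm$, we see that $X^\pm=X_{u^\pm}$ annihilates $H$, $C$ and $F$. So does $X^0=X_{\{u^+,u^-\}}$. It remains to observe that $\{u^+,u^-\}^2=J$ on $Z$. $\square$

**Proof of theorem 1.2.** (a) Suppose that $\Lambda$ is such a distribution. Let $z\in Z\cap\mathcal L$ be a real planar point as above, and let $\Lambda_z$ be the complexified pullback of $\Lambda$ at $z$. We measure lengths in the unscaled elements, where the vectors $X_{\delta^\pm}$ are bounded. They are tangent to the level by (6). By (6), (9) and proposition 3.1, every unit vector $v\in\Lambda_z$ satisfies
$$|\omega(X_{\delta^\pm},v)|\;\operatorname{dist}(X_{\delta^\pm},\Lambda_z)=O(\varepsilon^{n-5}).$$
As $\varepsilon\to0$, $\Lambda_z$ converges to a subspace which is its own orthogonal in the tangent space of the level. Hence the supremum over $v$ of the first factor is at least a fixed multiple of the second. The distance is therefore $O(\varepsilon^{(n-5)/2})$, and so is $\omega(X_{\delta^+},X_{\delta^-})$. For $n=16$ this contradicts (8).

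(b) Suppose that $f_1,\dots,f_n$ are such integrals, and let $\Xi$ be the pullback of $df_1\wedge\dots\wedge df_n$ by $N_\varepsilon^-$. The hypotheses say that $\Xi\ne0$ and $\omega\wedge\Xi=0$ on the level. Contracting the last identity with $X^+$ and $X^-$ gives $\omega(X^+,X^-)\,\Xi=0$, a contradiction. $\square$

## 4. First integrals of the planar problem.

In this section $d=2$, $\mathcal L=\mathcal L_{h,c}$, and $f$ is as in theorem 1.1. We show first that $f$ is constant on an open family of ejections, and then that these values determine $f$.

For $y$ we use the coordinates $(\varrho,\varphi,\eta)$, where $\eta_5,\dots,\eta_N$ are the positions of the remaining bodies relative to the center of mass of the first four. Let $(p_\varrho,p_\varphi,p_\eta)$ be the conjugate momenta, so that $C'=p_\varphi+\sum\eta_i\wedge p_{\eta_i}$. On the level we eliminate $h_1$ and $p_\varphi$, and use the other unscaled elements as coordinates.

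### 4.1. The values on collision motions.

The real passage from $\hat t=-T$ to $\hat t=T$ tends to the identity. Hence $f\circ N_0^-=f\circ N_0^+$ on the data of the level. We call this analytic function $f_0$.

**Lemma 4.1.** *The function $f_0$ does not depend on $\theta_1$, $\theta_2$, $h_2$ or $p_\varrho$.*

*Proof.* By lemma 2.1 and (3), the first derivatives of $F=f\circ N^-_\varepsilon$ in our coordinates are bounded. Those with respect to the components of $b$ converge to the derivatives of $f_0$. Extend $J$ outside $Z$ independently of $\tau_2$ and $\ell_2$. At the real points of $Z\cap\mathcal L$, formulas (7) and (12) give
$$\begin{aligned}
X_{\operatorname{Re}\delta^+}&=-\partial_{h_2}+O(\varepsilon),\\
\varepsilon^{-2}X_{\operatorname{Im}\delta^+}&=(\hat\ell_1/k_1)^2\,\partial_{\theta_1}-(\hat\ell_2/k_2)^2\,\partial_{\theta_2}+O(\varepsilon),\\
X_{\log J}&=\frac{20}{\ell_1}\,\partial_{\theta_1}+\frac{10}{\varrho}\,\partial_{p_\varrho}+O(\varepsilon).
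\end{aligned}\tag{13}$$
These three vectors annihilate $F$ by corollary 3.3. Multiplying the last one by $\varepsilon$ and letting $\varepsilon\to0$, we find that $f_0$ is independent of $h_2$, $\theta_1$ and $\theta_2$.

Now let $\theta_1$ make a full turn, with $\tau_2,\ell_2$ given by (11) and the other coordinates fixed. We obtain a closed curve in $Z\cap\mathcal L$ with tangent vector $\partial_{\theta_1}+O(\varepsilon^3)$. The average of $\partial_{\theta_1}F$ along it is therefore $O(\varepsilon^3)$. Averaging the equation $X_{\log J}F=0$ and letting $\varepsilon\to0$ gives $\partial_{p_\varrho}f_0=0$. $\square$

### 4.2. Motions with two simultaneous collisions.

Let $\Sigma\subset\mathcal L$ be the set swept out by the ejections. By lemma 2.1 it is an immersed submanifold of codimension three. Let $T_j(\theta_j)$ be the value at $e_j$ of the quadratic part of $W_j(\cdot,y)$. We consider the open set of configurations $y$ for which neither $T_1$ nor $T_2$ is constant. It contains those for which the remaining bodies are far enough from the first four.

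**Lemma 4.2.** *Let $y$ be in this set, and let $C'(y,p)=c$. There is $\Pi>0$ such that, for each small $\nu>0$, the level $\mathcal L$ contains a motion with the following properties.*

*1. It begins with an ejection whose datum $b_\nu$ has the given $(y,p)$, except that $p_\varrho$ is increased by $1/\nu$.*

*2. It ends after a time $\nu^3(\Pi+O(\nu))$ with a collision, of datum $b_\nu'$. In between, $q_j=O(\nu^2)$.*

*3. The three dimensional disc obtained by varying $\theta_1,\theta_2,h_2$ in $N^-_0(b'_\nu)$ is transversal in $\mathcal L$ to the branch of $\Sigma$ containing the motion.*

*Proof.* Let $\iota$ be the change of $p$ which increases $p_\varrho$ by one at the given $y$. Put
$$q_j=\nu^2\tilde q_j,\qquad t=\nu^3\tilde t,\qquad p=\nu^{-1}\iota+\tilde p.$$
In this proof the elements are those of the rescaled binaries. The equations are analytic at $\nu=0$. Each binary is a Kepler problem with perturbing potential $\nu^6\big(|\tilde q_j|^2\,T_j(\arg\tilde q_j)+O(\nu)\big)$, and the derivative of $(y,\tilde p)$ is $O(\nu^2)$. The equation $H=h$ becomes
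$$h_1+h_2=-\tfrac12\|\iota\|^2+O(\nu).\tag{14}$$
The Kepler periods $\Pi_j(h_j)=2\pi k_j(-2h_j)^{-3/2}$ have positive derivatives. For $\nu=0$ there is a unique solution of (14) for which they are equal, and we call their common value $\Pi$.

Follow the ejection with datum $(\theta,\mathbf h,y,\tilde p)$ from time $0$ to time $\Pi/2$. Follow backwards to the same time the collision with datum $(\theta',\mathbf h',y',\tilde p')$ occurring at a time $\Pi'$ close to $\Pi$. By the Picard iteration of lemma 2.1, both motions depend analytically on their data and on $\nu$. They coincide if and only if their elements agree at time $\Pi/2$, with $\tau_j$ shifted by one period. These conditions have the form
$$(\theta',\mathbf h',y',\tilde p')=(\theta,\mathbf h,y,\tilde p)+O(\nu),\qquad \Pi_j(h_j)=\Pi'+O(\nu),$$
$$A_j\,T_j'(\theta_j)+B_j\,T_j'(\theta_j')=O(\nu).$$
The last equation is the equality of the angular momenta $\ell_j$, divided by $\nu^6$. Its positive coefficients are the integrals of $|\tilde q_j|^2$ over the two unperturbed arcs.

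Each $T_j$ is a nonconstant quadratic form on the circle, so it has a nondegenerate critical point. Choosing $\theta_j=\theta_j'$ there gives a solution for $\nu=0$. At this solution the system, together with (14), has an invertible differential with respect to all the variables other than $(y,\tilde p)$. The implicit function theorem proves the first two statements.

For small $\nu$ the differential is also invertible with respect to all the variables other than $(y',\tilde p')$. Hence no nonzero vector tangent to the disc is tangent to $\Sigma$. Since the dimensions are complementary, this proves the third statement. $\square$

**Proposition 4.3.** *The function $f_0$ is locally constant over the above open set of configurations $y$.*

*Proof.* By lemma 4.1, $f_0$ is a function of $\varrho$ and $\zeta=(\varphi,\eta,p_\eta)$. Let $\dot\zeta$ denote the derivative of $\zeta$ in the problem of $N-2$ bodies. It does not involve $p_\varrho$. Along the motion of lemma 4.2 we have
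$$\Delta\varrho=\nu^2\,\Pi/\mu+O(\nu^3),\qquad \Delta\zeta=\nu^3\,\Pi\,\dot\zeta+o(\nu^3),$$
where $\mu$ is the reduced mass of the two centers. Also $f_0(b_\nu')=f_0(b_\nu)$, because $f$ is a first integral. The terms of order $\nu^2$ show that $\partial_\varrho f_0=0$ on the whole open set. The terms of order $\nu^3$ then give
$$\frac{p_\varphi}{\mu\varrho^2}\,\partial_\varphi f_0+\dot\eta\cdot\partial_\eta f_0+\sum_{i\geq5}\xi_i\cdot\frac{\partial W_0}{\partial\eta_i}=0,\qquad \xi_i=\frac{\partial f_0}{\partial p_{\eta_i}}.\tag{15}$$

Fix a generic $\zeta$ and continue (15) to complex values of $\varrho$. The second center is at $\varrho\,u$, for a fixed nonzero real vector $u$. Its interaction with the body $i$ contributes to (15) a nonzero multiple of
$$\frac{\xi_i\cdot(\eta_i-\varrho u)}{\big((\eta_i-\varrho u)\cdot(\eta_i-\varrho u)\big)^{3/2}}.$$
The denominator vanishes at two conjugate values of $\varrho$, at which all the other terms are regular. So the numerator vanishes at both. The two corresponding vectors $\eta_i-\varrho u$ span $\mathbb C^2$, hence $\xi_i=0$.

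Thus $f_0$ does not depend on $p_\eta$. The first two terms of (15) must vanish separately, since only the first depends on $\varrho$. As $\dot\eta$ is an invertible linear function of $p_\eta$, we get $\partial_\eta f_0=0$. We also get $\partial_\varphi f_0=0$, unless $p_\varphi$ vanishes identically. This happens only for $N=4$ and $c=0$, and in that case the invariance under rotations gives the same conclusion. $\square$

**Proof of theorem 1.1.** Fix one of the motions of lemma 4.2. By proposition 4.3, after subtracting a constant, $f$ vanishes on the branch of $\Sigma$ containing this motion.

We apply section 3 to the datum $b_\nu'$. Varying $\theta_1,\theta_2,h_2$, with $\tau_2,\ell_2$ given by (11), defines a real three dimensional disc in $Z\cap\mathcal L$. By lemma 2.1, its image under $N_\varepsilon^-$ converges in the $C^1$ topology to the disc of lemma 4.2. Hence for small $\varepsilon$ it meets $\Sigma_\varepsilon=(N_\varepsilon^-)^{-1}(\Sigma)$ at some point $z$. By (13), the span of $X^+(z),X^-(z),X^0(z)$ tends to the span of $\partial_{\theta_1},\partial_{\theta_2},\partial_{h_2}$. It is therefore a complement of the complexified space $T_z\Sigma_\varepsilon$ in the tangent space of the level.

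Suppose that the Taylor series of $F=f\circ N_\varepsilon^-$ at $z$ is not zero, and consider its lowest homogeneous part. This polynomial vanishes on $T_z\Sigma_\varepsilon$. By corollary 3.3 it is invariant under translations in the complementary space. So it is zero, a contradiction. Thus $f$ vanishes on an open set, and we conclude by the following proposition. $\square$

**Proposition 4.4.** *For $d=2$ and $N\ge4$, the manifold $\mathcal L_{h,c}$ is connected.*

*Proof.* Over a configuration $x$, the velocities of the level form a sphere of dimension $2N-4$ with squared radius $g(x)=2h+2U-c^2/I$. At a regular point of the level with $g=0$ we have $dg\neq0$. The part over $\{g>0\}$ is therefore dense, and it suffices to prove that $\{g>0\}$ is connected.

This set meets each ray in an interval, which is nonempty exactly when $U\sqrt I>u_0$, where $u_0=|c|\sqrt{2\max(-h,0)}$. So we must prove that $\{U\sqrt I>u_0\}$ is connected in $\mathbb CP^{N-2}\setminus K$, where $K$ is the union of the collision hyperplanes.

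In an affine chart $\log U$ is plurisubharmonic and $\log I$ is strictly plurisubharmonic. Hence $U\sqrt I$ has no local maximum, and every component of our set accumulates on $K$. Since $N\ge4$, the set $K$ is connected. It has a connected open neighborhood on which $U\sqrt I>u_0$, and this neighborhood remains connected when $K$ is removed. Thus there is only one component. $\square$

## 5. The three body problem.

With three bodies there are no simultaneous binary collisions. The following simple consequence of classical results shows that the hypothesis $N\geq4$ is necessary.

**Proposition 5.1.** *Let $N=3$, $h\ge0$ and $c\ne0$. There are finitely many real analytic first integrals on $\mathcal L_{h,c}$ whose differentials have, at each point, the direction of the flow as common kernel. The same holds on the quotient by the rotations which fix $c$.*

*Proof.* By the regularization of binary collisions [10, 17], $\mathcal L_{h,c}$ is an open subset of an analytic manifold $\tilde{\mathcal L}$, to which the vector field $X_H/U$ extends analytically without zeros. Charts at the collisions are given by the variables $(\theta,\ell,s,y,p)$ of section 2.1, for a single binary. Since $c\ne0$, Sundman's theorem [17] says that there is no triple collision and that the regularized motions are defined for all $t\in\mathbb R$.

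The function $\dot I$ is analytic on $\tilde{\mathcal L}$, because $q\cdot\dot q=\partial r/\partial s$. Its derivative along the regularized field is $2+4h/U>0$. It vanishes somewhere on each motion. Otherwise $I$ would be bounded on a half line of times, on which $\ddot I\ge 2U$ would have a positive lower bound, and this is impossible.

Hence every motion crosses the analytic hypersurface $\{\dot I=0\}$ exactly once, transversally. The projection onto this hypersurface along the motions is an analytic submersion. We compose it with an analytic embedding of the hypersurface in a Euclidean space, which exists by Grauert's theorem [7]. The components of the resulting map are the required integrals. Since $c\neq0$, the rotations fixing $c$ act freely, and the same argument applies to the quotient. $\square$
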